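\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mthm2}{Second Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\times}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\In}{In}

\begin{document}

\title[An exotic $\R^4$ covering a closed $4$-manifold]
{An exotic $\R^4$ as the universal cover of a closed $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed smooth $4$-manifold whose universal cover is homeomorphic but not diffeomorphic to $\R^4$, answering a question from Kirby's problem list. The same topological manifold has a second smooth structure, covered by the standard $\R^4$, and its fundamental group can be taken to be word-hyperbolic.
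\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed connected smooth $4$-manifold, and let $\wt X$ be its universal cover with the lifted smooth structure. We call $X$ \emph{aspherical} if $\wt X$ is contractible. An \emph{exotic $\R^4$} is a smooth manifold which is homeomorphic but not diffeomorphic to $\R^4$. It is \emph{small} if each of its compact subsets has a neighborhood which embeds smoothly in the standard $\R^4$. There are uncountably many exotic $\R^4$'s and only countably many closed smooth $4$-manifolds, so most of the former do not cover any of the latter. It is an old question whether even one of them does; see \cite[Problem~4.79]{Kirby} and \cite{Gompf}.

Our first theorem answers this question:

\begin{mthm}
There are closed oriented smooth $4$-manifolds $X$ and $X'$, homeomorphic to each other, such that
\begin{itemize}
\item the universal cover of $X$ is a small exotic $\R^4$, and
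\item the universal cover of $X'$ is diffeomorphic to the standard $\R^4$.
\end{itemize}
\end{mthm}

\noindent There is no analogue in other dimensions, where Euclidean space has a unique smooth structure. The familiar aspherical $4$-manifolds cannot serve as $X$ either. If a closed $4$-manifold has a Riemannian metric of non-positive curvature, its universal cover is standard by the Cartan--Hadamard theorem. If it fibers smoothly with aspherical base and fiber of positive dimensions, its universal cover is the product of theirs, and these are Euclidean by uniformization and geometrization.

Exotic $\R^4$'s which cover \emph{non-compact} manifolds are known to be plentiful \cite{Gompf}, while Taylor \cite{Taylor} found examples which are not non-trivial covers at all. The closest earlier result on closed manifolds is due to Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}. They applied the reflection group trick of Davis \cite{Davis} to an exotic pair with boundary, and obtained closed aspherical $4$-manifolds which are homeomorphic but not diffeomorphic. (See \cite{KLMM} for exotic diffeomorphisms of closed aspherical $4$-manifolds.) Their examples are distinguished by the genera of homologically essential surfaces, and a contractible cover contains no such surfaces. We also close up our manifolds by reflections, but the difference between the two smooth structures now survives in every cover:

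\begin{mthm2}
There is a word-hyperbolic group acting freely, properly discontinuously and cocompactly on the topological manifold $\R^4$, which preserves both a standard and an exotic smooth structure. No connected cover of one of the two smooth quotients, finite or infinite, is diffeomorphic to a cover of the other.
\end{mthm2}

We rely on two deep results, one from gauge theory and one from the topological theory of $4$-manifolds:

\begin{theorem}[Bi\v{z}aca--Gompf \cite{BG}; see also {\cite[\S 9.3]{GS}}] \label{BGthm}
There is a ribbon disk in $B^4$ with the following property. Attach to its exterior, along a $0$-framed meridian, the Casson handle with a single positive double point at each stage. Then the interior of the resulting manifold is an exotic $\R^4$.
\end{theorem}

\begin{theorem}[Freedman, Freedman--Quinn {\cite[7.1A and 10.7A]{FQ}}] \label{FQthm}
A closed orientable $4$-manifold with fundamental group $\Z$ and Euler characteristic zero is homeomorphic to $S^1 \x S^3$. A compact $5$-dimensional topological $h$-cobordism with fundamental group $\Z$, with a given product structure over the boundary, is homeomorphic to a product extending that structure.
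\end{theorem}

As in Baykur \cite{Baykur}, we use a map to a lower dimensional base to write down coverings explicitly, and then test these coverings against a theorem from gauge theory. Our base is the circle. The manifold in Theorem~\ref{BGthm} is periodic except at its beginning, where the disk exterior sits. We insert a copy of this beginning between every two stages of the Casson handle. This gives a chain which is periodic in both directions, and so covers a compact manifold $W \simeq S^1$. The main point is that the inserted copies cannot undo the exoticness, because each of them embeds in a product. Read in the opposite direction, the boundary of the chain bounds a second chain, which covers the mapping torus $W'$ of a self-embedding of a solid torus. Theorem~\ref{FQthm} shows that $W$ and $W'$ are homeomorphic, and reflections turn them into $X$ and $X'$.

The Second Main Theorem is a consequence of this construction. By Proposition~\ref{hyperbolic} below, the manifolds in the Main Theorem can be chosen with word-hyperbolic fundamental group. A homeomorphism $X \to X'$ lifts to an equivariant homeomorphism of the universal covers, and we use it to put both smooth structures on the same copy of $\R^4$. The deck group preserves each of them. A diffeomorphism between a cover of $X$ and a cover of $X'$ would lift to a diffeomorphism of the universal covers, which the Main Theorem excludes.

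In the next section we prove the Main Theorem, first building $W$ and $W'$ and then closing them up. We then discuss the fundamental group, and end with the questions that our method leaves open.

\section{Proofs}

Every PL $4$-manifold has a compatible smooth structure, unique up to diffeomorphism, and every smooth manifold has a compatible PL structure, unique up to PL homeomorphism; see \cite{HM}. To avoid corners we therefore work in the PL category, using \cite{RS} for the standard facts. Manifolds are oriented, embeddings are PL, the symbol $\cong$ stands for PL homeomorphism, and $I=[0,1]$. The word \emph{homeomorphism} on its own is meant in the topological sense.

\subsection{The proof of the Main Theorem.} \

Say that a compact subset of a $4$-manifold $Z$ is \emph{enclosed} in $Z$ if it lies in the interior of a PL $4$-ball in $Z$. We use the following classical criterion.

\begin{lemma} \label{criterion}
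A $4$-manifold $Z$ satisfies $Z \cong \R^4$ if and only if every compact subset of $Z$ is enclosed in $Z$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. If it holds, then $Z$ is a union of balls $B_j$ with $B_j \subset \Int B_{j+1}$. By the PL annulus theorem each $B_{j+1} \setminus \Int B_j$ is a product $S^3 \x I$, so $Z \cong \R^4$.
\end{proof}

\vspace{0.1in}
\noindent\textbf{Modifying a kinky handle.}

Let $H = D^2 \x D^2$ be the $2$-handle, with attaching region $\partial_- H = S^1 \x D^2$ and belt region $V = D^2 \x S^1$. A \emph{block} is a compact $4$-manifold $A$ with two disjoint parametrized copies $\partial_- A$ and $\partial_+ A$ of $S^1 \x D^2$ in its boundary. One of the two may be absent. We orient $\partial_- A$ in the same way as $\partial_- H$, and $\partial_+ A$ in the opposite way. We write $AB$ for the block obtained by identifying $\partial_+ A$ with $\partial_- B$.

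If $T \subset \partial A$ is a solid torus, we say that $A$ is a \emph{collar on $T$} when $(A,T) \cong (T \x I, T \x \{0\})$. Gluing such a collar to a manifold $Z$ along $T$ gives back $Z$, by a PL homeomorphism which is the identity on $Z$ outside any given neighborhood of $T$.

Let $K$ be the kinky handle with one positive double point. Its attaching region is $\partial_- K$, and $\partial_+ K$ is the solid torus to which the next stage of a Casson handle is attached, both with their standard framings. We need three standard properties (see \cite{Casson} or \cite[\S 6.1]{GS}):
\begin{itemize}
\item[(K1)] $K$ is a collar on $\partial_+ K$; in particular $K \cong S^1 \x B^3$.
\item[(K2)] The inclusion of $\partial_- K$ in $K$ is null-homotopic.
\item[(K3)] $KH \cong H$ as blocks.
\end{itemize}

Let $E_0$ be the disk exterior in Theorem~\ref{BGthm}, with $\partial_+ E_0$ the meridional solid torus, so that $E_0 H \cong B^4$. The exotic $\R^4$ of that theorem is the increasing union of the interiors of the $E_0 K^n$. By Lemma~\ref{criterion}, it contains a compact set $Q$ which is not enclosed in it. Fix $n \geq 1$ such that $Q$ lies in the interior of $E = E_0 K^n$. Then $EH \cong B^4$ by (K3), and
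\begin{equation} \label{notenclosed}
Q \text{ is not enclosed in } EK^j \text{ for any } j \geq 0 .
\end{equation}

The next lemma is a form of the observation of Gordon and Sumners \cite{GoS} that the Whitehead double of a slice knot is doubly slice.

\begin{lemma} \label{invertible}
The inclusion $\partial_+ E \to E$ is a homotopy equivalence. Moreover, $E$ embeds in a collar on $\partial_+ E$, by an embedding which is the identity on $\partial_+ E$.
\end{lemma}

\begin{proof}
Write $E = FK$, where $F = E_0 K^{n-1}$. Then $E \x I$ is the union of $F \x I$ and $K \x I$ along $\partial_- K \x I$. The sets $\partial_\pm K \x I$ are regular neighborhoods of disjoint circles $c_\pm$ in $\partial(K \x I) \cong S^1 \x S^3$. By (K1) and (K2), the circle $c_+$ generates the fundamental group and $c_-$ is null-homotopic. Homotopic links in a $4$-manifold are ambient isotopic. We can therefore write
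\[ K \x I \cong B^5 \,\natural\, (S^1 \x B^4) \]
so that $\partial_- K \x I$ lies in the first summand and $c_+ = S^1 \x \{pt\}$ lies in the second. Hence $E \x I \cong Z \,\natural\, (S^1 \x B^4)$, where $Z = (F \x I) \cup B^5$. The $2$-handle $H \x I$, attached along $c_+$, cancels the second summand, so $Z \cong EH \x I \cong B^5$. Thus
\[ (E \x I, c_+) \cong (S^1 \x B^4, S^1 \x \{pt\}), \]
which proves the first claim.

Let $N$ be the closure of the complement of $\partial_+ E \x I$ in $\partial (E \x I) \cong S^1 \x S^3$. By the uniqueness of regular neighborhoods, $N \cong S^1 \x B^3$. Its boundary is parametrized as $S^1 \x \partial(D^2 \x I)$, and every PL self-homeomorphism of $S^1 \x S^2$ extends over $S^1 \x B^3$ \cite{Gluck}. So $N$ is a collar on $\partial_+ E \x \{0\}$. It contains $E \x \{0\}$, which proves the second claim.
\end{proof}

We now give $E$ a second solid torus, parallel to the first. Choose disjoint disks $d_0, d_-, d_+$ in $\partial B^3$, and put
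\[ G = E \cup_{\partial_+ E \,=\, S^1 \x d_0} (S^1 \x B^3), \qquad \partial_\pm G = S^1 \x d_\pm . \]
All three solid tori are parametrized by products of the identity of $S^1$ with suitably oriented parametrizations of the disks. The piece $S^1 \x B^3$ can be absorbed into a neighborhood of $\partial_+ E$ of the form $S^1 \x (\text{half-ball})$. Therefore
\begin{equation} \label{GisE}
(G, \partial_+ G) \cong (E, \partial_+ E),
\end{equation}
by a map which respects the parametrizations and is the identity on $Q$. Our substitute for the kinky handle is the block
\[ A = GK . \]

\begin{lemma} \label{blockA}
The block $A$ has the following properties.
\begin{itemize}
\item[(A1)] The inclusion of $\partial_+ A$ in $A$ is a homotopy equivalence.
\item[(A2)] The inclusion of $\partial_- A$ in $A$ is null-homotopic.
\item[(A3)] $AH \cong H$ as blocks.
\item[(A4)] $A$ embeds in $K$, by an embedding which restricts to the identifications $\partial_\pm A = \partial_\pm K$ given by the parametrizations.
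\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{invertible}, $G$ deformation retracts to $S^1 \x B^3$, and hence to $\partial_+ G = \partial_- K$. So (A1) and (A2) follow from (K1) and (K2).

By (K3) we have $AH \cong GH$ as blocks, and by \eqref{GisE} the underlying manifold is $EH \cong B^4$. Take an arc $\alpha$ in $\partial B^3$ from $\partial d_-$ to $\partial d_+$ whose interior misses the three disks. The annulus $S^1 \x \alpha$ and a disk $D^2 \x \{pt\}$ in the belt region of $H$ together form a disk in $\partial(GH) \cong S^3$. This disk meets $\partial_- G$ exactly in its boundary, which is a longitude $S^1 \x \{pt\}$. So $\partial_- G$ is an unknotted solid torus with the zero framing, and (A3) follows.

By Lemma~\ref{invertible} again, $G$ embeds in $S^1 \x (B^3 \cup (d_0 \x I))$ by a map which is the identity on $S^1 \x B^3$. As a block, the target is the product $(S^1 \x D^2) \x I$. Gluing this product to $K$ gives back the block $K$, which proves (A4).
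\end{proof}

\vspace{0.1in}
\noindent\textbf{Two manifolds over the circle.}

Let $W$ be the compact $4$-manifold obtained from $A$ by identifying $\partial_+ A$ with $\partial_- A$. The resulting solid torus defines a map $W \to S^1$, and the associated infinite cyclic cover is
\[ \wt W = \cdots AAA \cdots . \]
We call a union of finitely many consecutive copies of $A$ a \emph{stack}. We regard $Q$ as a subset of one fixed copy of $A$ in $\wt W$.

\begin{proposition} \label{chain}
The manifold $\wt W$ is contractible, each of its stacks embeds in $B^4$, and $Q$ is not enclosed in $\wt W$.
\end{proposition}

\begin{proof}
By (A1), a stack $A^j$ deformation retracts to $\partial_+ A^j$. By (A2), it is therefore null-homotopic in $A^j A$. So all homotopy groups of $\wt W$ vanish. By (A3), we have $A^j \subset A^j H \cong B^4$.

If $Q$ is enclosed in $\wt W$, then it is enclosed in a stack $A^p (GK) A^q$, where the displayed copy of $G$ is the one containing $Q$. Apply (A4) to the other $p+q$ copies of $A$. These embeddings fit together to give an embedding
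\[ A^p \, G K \, A^q \hookrightarrow K^p \, G \, K^{q+1} \]
which is the identity on $G$. By (K1), the leftmost copy of $K$ is a collar on the solid torus along which it is attached, and so it can be absorbed. Repeating this $p$ times and then using \eqref{GisE}, we get
\[ K^p G K^{q+1} \cong G K^{q+1} \cong E K^{q+1}, \]
by maps which are the identity on $Q$. So $Q$ is enclosed in $EK^{q+1}$, contrary to \eqref{notenclosed}.
\end{proof}

We next find a second manifold with the same boundary. In terms of Kirby diagrams this is an exchange of a dot and a zero, as for Akbulut's cork \cite{Akbulut}, but no diagram will be needed. Identify $AH$ with $H$ by (A3). The belt region of the handle attached to $A$ then becomes the image of an orientation-preserving embedding
\[ \varphi \colon V \to \Int V . \]
The closure of $\partial A \setminus (\partial_- A \cup \partial_+ A)$ is $V \setminus \Int \varphi(V)$, and the gluing which defines $W$ identifies its two boundary tori by $\varphi$. So the boundary of $W$ is the connected $3$-manifold
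\[ Y = \big( V \setminus \Int \varphi(V) \big) \big/ \big( x \sim \varphi(x) \text{ for } x \in \partial V \big). \]
Define
\[ W' = (V \x I) \big/ \big( (x,0) \sim (\varphi(x),1) \text{ for } x \in V \big). \]
The boundary of $W'$ consists of $(V \setminus \Int \varphi(V)) \x \{1\}$ and $\partial V \x I$. Absorbing the second piece into the first, we identify $\partial W'$ with $Y$. The infinite cyclic cover $\wt W'$ is a chain of copies of $V \x I$, and we define its stacks as before.

\begin{proposition} \label{twin}
The manifold $\wt W'$ is contractible, and each of its stacks is PL homeomorphic to $S^1 \x B^3$. The identity of $Y$ extends to a homeomorphism $W \to W'$.
\end{proposition}

\begin{proof}
In the ball $AH$, the core of $\varphi(V)$ bounds the cocore of the attached handle. By (A2), the core of $\partial_- A$ bounds a singular disk which misses this cocore. So the two circles have linking number zero, that is, $\varphi$ is null-homotopic. Each copy of $V \x I$ in $\wt W'$ is a collar on the solid torus $V \x \{0\}$, along which it is glued to the following copy. Hence each stack is PL homeomorphic to $V \x I$, and is null-homotopic in a longer stack. This proves the first assertion.

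Thus $W$ and $W'$ are both homotopy equivalent to $S^1$. With suitable choices of generators, the maps from $\pi_1(Y)$ to $\pi_1(W) = \Z$ and to $\pi_1(W') = \Z$ agree, since both are given by the intersection number with the torus $\partial V \subset Y$. They are onto because this torus is non-separating. The closed orientable manifold
\[ W \cup (Y \x I) \cup W' \]
therefore has fundamental group $\Z$, and its Euler characteristic is zero. By Theorem~\ref{FQthm} it is homeomorphic to $\partial (S^1 \x B^4)$. The resulting inclusions of $W$ and $W'$ in $S^1 \x B^4$ induce isomorphisms on $\pi_1$. They are homotopy equivalences, since all three spaces are aspherical. So $S^1 \x B^4$ is an $h$-cobordism from $W$ to $W'$ which restricts to $Y \x I$ over the boundary, and the second part of Theorem~\ref{FQthm} gives the homeomorphism.
\end{proof}

\vspace{0.1in}
\noindent\textbf{Closing up by reflections.}

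We recall the reflection group trick from \cite{Davis} and \cite[Chapter~11]{DavisBook}. Let $Z$ be either $W$ or $W'$. Fix a flag PL triangulation $L$ of $Y$, for instance the barycentric subdivision of any PL triangulation. For a vertex $v$ of $L$, let $Y_v$ be its dual $3$-cell, that is, its closed star in the barycentric subdivision of $L$. For $x \in Z$ put $S(x) = \{ v : x \in Y_v \}$. This set is empty if $x \notin Y$, and spans a simplex of $L$ otherwise. Let $C_0$ be the elementary abelian $2$-group with basis the vertices of $L$, and set
\[ D(Z) = (C_0 \x Z) / \sim , \qquad (c,x) \sim (c',x) \iff c^{-1}c' \in \langle S(x) \rangle . \]
This is a closed connected orientable PL $4$-manifold. We define
\[ X = D(W), \qquad X' = D(W') , \]
with their compatible smooth structures. The homeomorphism of Proposition~\ref{twin} is the identity on $Y$, so it induces a homeomorphism $X \to X'$.

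The triangulation $L$ lifts to a flag triangulation $\wt L$ of $\partial \wt Z$. Let $C$ be the right-angled Coxeter group generated by the vertices of $\wt L$, in which two generators commute when they span an edge. The same formula defines a PL $4$-manifold without boundary
\[ U(Z) = (C \x \wt Z)/\sim . \]
It is a locally finite union of \emph{chambers} $c\wt Z$, for $c \in C$. The deck group $\Z$ of $\wt Z$ permutes the generators of $C$, and $\Lambda = C \rtimes \Z$ acts properly on $U(Z)$, with stabilizers conjugate to the groups $\langle S(x) \rangle$. Consider the homomorphism $\Lambda \to C_0$ which kills $\Z$ and sends each vertex of $\wt L$ to its image in $L$. It is injective on the stabilizers. Its kernel therefore acts freely, and the quotient is $D(Z)$.

The following lemma is due to Davis. We include its proof because $C$ is not finitely generated.

\begin{lemma} \label{chambers}
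The manifold $U(Z)$ is the union of submanifolds $\wt Z = P_1 \subset P_2 \subset \cdots$, where $P_m$ is obtained from $P_{m-1}$ by gluing on a chamber along a $3$-ball $\beta_m$ in the boundary of both. Every compact subset of $U(Z)$ lies in some $P_m$. In particular, $U(Z)$ is contractible and is the universal cover of $D(Z)$.
\end{lemma}

\begin{proof}
Let $\ell$ be the word length in $C$, and let $\In(c)$ be the set of generators $v$ with $\ell(cv) < \ell(c)$. Call $c'$ a \emph{prefix} of $c$ if $\ell(c) = \ell(c') + \ell(c'^{-1}c)$. We use two standard facts \cite[Chapter~4]{DavisBook}. First, the elements of $\In(c)$ commute, so for $c \neq 1$ they span a simplex of the flag complex $\wt L$. Second, if a set $S$ of generators is disjoint from $\In(c)$, then $c$ is a prefix of every element of $c \langle S \rangle$.

The group $C$ is countable, and each element has finitely many prefixes. So we can list its elements as $1 = c_1, c_2, \ldots$ in such a way that each comes after all of its proper prefixes. Let $P_m$ be the union of the first $m$ chambers. The chambers containing the point $(c_m,x)$ are indexed by $c_m \langle S(x) \rangle$. By the second fact, one of them precedes $c_m \wt Z$ exactly when $S(x)$ meets $\In(c_m)$. Hence $\beta_m = c_m \wt Z \cap P_{m-1}$ is the union of the dual cells of the vertices in $\In(c_m)$. This is a regular neighborhood of a simplex in $\partial \wt Z$, and so is a $3$-ball. Inductively $P_{m-1}$ is a manifold, and $\beta_m$ lies in its boundary because every point of $\beta_m$ is a limit of points outside $P_{m-1}$. The remaining claims follow from local finiteness and the contractibility of $\wt Z$.
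\end{proof}

\vspace{0.1in}
\noindent\textbf{Finishing the proof.}

We first show that $U(W') \cong \R^4$. The argument is the one used by McMillan \cite{McMillan} for products of contractible open $3$-manifolds with a line. We claim that every compact set $J \subset P_m$ lies in a compact submanifold of $P_m$ which is a boundary sum of copies of $S^1 \x B^3$. For $m=1$ this follows from Proposition~\ref{twin}. For $m>1$, take such a submanifold of $P_{m-1}$ containing $(J \cap P_{m-1}) \cup \beta_m$, and a stack in the last chamber containing $\beta_m$ and the rest of $J$. These meet exactly in $\beta_m$, and their union proves the claim.

Such a boundary sum is a regular neighborhood of a finite graph in the simply connected $4$-manifold $U(W')$. By general position, an ambient isotopy moves the graph into the interior of a ball. By the uniqueness of regular neighborhoods, a further isotopy moves the whole neighborhood there. So every compact subset of $U(W')$ is enclosed, and $U(W') \cong \R^4$ by Lemma~\ref{criterion}. It follows that the universal cover of $X'$ is diffeomorphic to $\R^4$, and that the universal cover $U(W)$ of $X$ is homeomorphic to $\R^4$.

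Now let the $P_m$ refer to $U(W)$, so that $Q \subset \Int P_1$. We claim that for $m>1$, every compact polyhedron $J$ with $Q \subset J \subset P_m$ embeds in $P_{m-1}$ by a map which is the identity on $Q$. Choose a stack $N$ in the last chamber which contains $\beta_m$ and the part of $J$ in that chamber. By Proposition~\ref{chain}, we may embed $N$ in $S^4$. Take a collar $\beta_m \x I$ on $\beta_m$ on the outside of $N$. The closure $B$ of the complement of this collar in $S^4$ is a $4$-ball, by Newman's theorem. It contains $N$, and $\beta_m \subset \partial B$. Hence
\[ J \subset P_{m-1} \cup_{\beta_m} N \subset P_{m-1} \cup_{\beta_m} B \cong P_{m-1} . \]
The last map can be taken to be the identity on $P_{m-1}$ outside a small neighborhood of $\beta_m$, and in particular on $Q$. This proves the claim.

By induction, every compact polyhedron in $U(W)$ which contains $Q$ embeds in $P_1 = \wt W$ by a map which is the identity on $Q$. If $Q$ were enclosed in $U(W)$, we could apply this to the enclosing ball and conclude that $Q$ is enclosed in $\wt W$, contrary to Proposition~\ref{chain}. So $U(W) \not\cong \R^4$ by Lemma~\ref{criterion}, and the universal cover of $X$ is an exotic $\R^4$. Finally, every compact polyhedron in $U(W)$ embeds in a stack of $\wt W$, and hence in $B^4$, so this exotic $\R^4$ is small. This completes the proof of the Main Theorem. \qed

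\begin{remark}
The ribbon disk of Theorem~\ref{BGthm} entered the proof only through $E_0H \cong B^4$ and \eqref{notenclosed}. Any slice disk for which the conclusion of that theorem holds would work equally well. What we need from \cite{BG}, beyond the existence of small exotic $\R^4$'s, is that all the stages of the Casson handle are the same.
\end{remark}

\subsection{Hyperbolicity of the fundamental group.} \

So far $L$ has been an arbitrary flag triangulation of $Y$. By a theorem of Przytycki and \'Swi\c{a}tkowski \cite{PS}, every triangulated $3$-manifold has a flag subdivision in which each circuit of length four has a diagonal. Let us take $L$ to be of this kind. Since $\pi_1(X)$ has finite index in $\Lambda = C \rtimes \Z$, it suffices to show that $\Lambda$ is word-hyperbolic.

Let $\Sigma$ be the Davis complex of $C$. It is a CAT(0) cube complex whose vertex links are copies of $\wt L$, and whose $1$-skeleton $\Sigma^{(1)}$ is the Cayley graph of $C$. The group $\Lambda$ acts transitively on its vertices, with stabilizer $\Z$. Since $\Z$ acts freely on the vertices of $\wt L$ with finitely many orbits, there are finitely many orbits of edges, and the edge stabilizers are finite.

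By Gromov's criterion \cite[4.2.C]{Gromov} (see also \cite[Appendix~I]{DavisBook}), our condition on $L$ implies that $L$ is CAT(1) when its simplices are metrized as vertex links of sufficiently small regular hyperbolic cubes. The cover $\wt L$ is then locally CAT(1) and has no closed local geodesic of length less than $2\pi$, so it is CAT(1) as well. With these cubes $\Sigma$ is a CAT($-1$) complex with finitely many shapes of cells, and is quasi-isometric to $\Sigma^{(1)}$; see \cite[I.7 and II.5]{BH}. So the graph $\Sigma^{(1)}$ is Gromov hyperbolic.

This graph is also \emph{fine}, meaning that each edge lies in only finitely many embedded circuits of any given length $k$. Indeed, such a circuit bounds a diagram of squares which is a disk, with area bounded in terms of $k$. Every square of the diagram is reached from the given edge by a chain of boundedly many squares, with consecutive ones sharing an edge. Each edge of $\Sigma$ lies in finitely many squares, because $\wt L$ is locally finite. So all these circuits lie in one finite subcomplex.

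By Bowditch's definition \cite{Bowditch}, the finitely generated group $\Lambda$ is therefore hyperbolic relative to the vertex stabilizer $\Z$. A finitely generated group which is hyperbolic relative to a word-hyperbolic subgroup is itself word-hyperbolic \cite[Corollary~2.41]{Osin}. We have proved:

\begin{proposition} \label{hyperbolic}
The manifolds $X$ and $X'$ in the Main Theorem can be chosen to have word-hyperbolic fundamental group.
\end{proposition}

\begin{remark}
Our construction involves many choices, but we do not know whether they lead to infinitely many different exotic $\R^4$'s. The proof also depends on embedding the stacks in $B^4$, so it does not decide whether an exotic $\R^4$ which is not small can cover a closed manifold. Nor does it decide whether $X$ can be taken homeomorphic to a fibered $4$-manifold such as $T^4$ or a product of surfaces.
\end{remark}

\begin{thebibliography}{99}

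\bibitem{Akbulut} S. Akbulut, \emph{A fake compact contractible $4$-manifold}, J. Differential Geom. \textbf{33} (1991), 335--356.

\bibitem{Baykur} R. \.{I}. Baykur, \emph{Virtual Betti numbers and the symplectic Kodaira dimension of fibered $4$-manifolds}, Proc. Amer. Math. Soc. \textbf{142} (2014), 4377--4384.

\bibitem{BG} \v{Z}. Bi\v{z}aca and R. E. Gompf, \emph{Elliptic surfaces and some simple exotic $\R^4$'s}, J. Differential Geom. \textbf{43} (1996), 458--504.

\bibitem{Bowditch} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Casson} A. Casson, \emph{Three lectures on new infinite constructions in $4$-dimensional manifolds}, in: \`A la recherche de la topologie perdue, Progr. Math. 62, Birkh\"auser, 1986, 201--244.

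\bibitem{Davis} M. W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. \textbf{117} (1983), 293--324.

\bibitem{DavisBook} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{DHHRS} M. Davis, K. Hayden, J. Huang, D. Ruberman and N. Sunukjian, \emph{Exotic aspherical $4$-manifolds}, arXiv:2411.19400.

\bibitem{FQ} M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem{Gluck} H. Gluck, \emph{The embedding of two-spheres in the four-sphere}, Trans. Amer. Math. Soc. \textbf{104} (1962), 308--333.

\bibitem{Gompf} R. E. Gompf, \emph{Group actions, corks and exotic smoothings of $\R^4$}, Invent. Math. \textbf{214} (2018), 1131--1168.

\bibitem{GS} R. E. Gompf and A. I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

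\bibitem{GoS} C. McA. Gordon and D. W. Sumners, \emph{Knotted ball pairs whose product with an interval is unknotted}, Math. Ann. \textbf{217} (1975), 47--52.

\bibitem{Gromov} M. Gromov, \emph{Hyperbolic groups}, in: Essays in group theory, Springer, 1987, 75--263.

\bibitem{HM} M. W. Hirsch and B. Mazur, \emph{Smoothings of piecewise linear manifolds}, Princeton University Press, 1974.

\bibitem{Kirby} R. Kirby (ed.), \emph{Problems in low-dimensional topology}, in: Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 35--473.

\bibitem{KLMM} H. Konno, J. Lin, A. Mukherjee and J. Mu\~noz-Ech\'aniz, \emph{Exotic diffeomorphisms on closed aspherical $4$-manifolds}, arXiv:2610.21083.

\bibitem{McMillan} D. R. McMillan, Jr., \emph{Cartesian products of contractible open manifolds}, Bull. Amer. Math. Soc. \textbf{67} (1961), 510--514.

\bibitem{Osin} D. V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006), no.~843.

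\bibitem{PS} P. Przytycki and J. \'Swi\c{a}tkowski, \emph{Flag-no-square triangulations and Gromov boundaries in dimension $3$}, Groups Geom. Dyn. \textbf{3} (2009), 453--468.

\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{Taylor} L. R. Taylor, \emph{An invariant of smooth $4$-manifolds}, Geom. Topol. \textbf{1} (1997), 71--89.

\end{thebibliography}

\end{document}
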